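\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\title[Compact ball quotients and short geodesics]{Compact ball quotients of every dimension whose fundamental group is generated by short geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\IB}{\mathbb B}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\calH}{\mathscr H}
\newcommand{\kh}{\mathfrak h}
\newcommand{\kl}{\mathfrak l}
\newcommand{\kp}{\mathfrak p}
\newcommand{\kq}{\mathfrak q}
\newcommand{\kr}{\mathfrak r}
\newcommand{\ks}{\mathfrak s}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}
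\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We first prove a Lefschetz theorem, uniform in the dimension, for compact ball quotients defined by hermitian lattices over the fifth cyclotomic integers: in all large dimensions, the hyperplanes orthogonal to the vectors of norm less than an absolute constant form a connected arrangement. We then show that the principal congruence subgroups of a fixed level are generated by fundamental groups of totally geodesic submanifolds of bounded dimension and volume. This gives closed complex hyperbolic manifolds of every dimension whose fundamental group is normally generated by closed geodesics of bounded length.
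\end{abstract}

\maketitle

\section{Introduction}

This paper is about generators of cocompact lattices in $\PU(n,1)$ when $n$ is large. We show that in every dimension some of these lattices are generated by elements whose translation length is bounded independently of $n$, and we deduce this from a Lefschetz theorem for totally geodesic divisors of bounded discriminant.

Arithmetic groups of higher rank often have very simple generators, as in Kneser's theorem on orthogonal groups generated by reflections~\cite{Kneser}. In rank one the situation is different. Vinberg~\cite{Vinberg} proved that real hyperbolic space of dimension at least $30$ carries no cocompact reflection group. On the complex ball, the reflection lattices of Deligne--Mostow~\cite{DM}, Mostow~\cite{Mostow} and Allcock~\cite{Allcock} live in dimension at most $13$, and the cocompact ones in much smaller dimension (see~\cite{Kapovich} for a survey). One may ask whether cocompact lattices in unbounded dimension can be generated by reflections, by torsion elements, or just by elements of bounded translation length. We know of no published answer to any of these questions. We answer the last one, which is the one that makes sense for manifolds. We do not settle the first two.

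A related problem is to decide which totally geodesic divisors carry the fundamental group of a ball quotient. The Lefschetz theorems of Oda~\cite{Oda}, Harris--Li~\cite{HL} and Bergeron~\cite{Bergeron} concern cohomology, and they allow arbitrary Hecke translates of a divisor. The hybrids studied by Paupert--Wells~\cite{PW} in dimension two show that stabilizers of hyperplanes of small discriminant may generate either a lattice or a thin group.

Let $\cO=\IZ[\zeta]$, where $\zeta$ is a primitive fifth root of unity. A hermitian $\cO$-lattice $(L,h)$ is \emph{Lorentzian} if it has signature $(n,1)$ at one archimedean place and is positive definite at the other. Then $\SU(L)$ acts cocompactly on the ball $\IB^n$. We write $d(L)$ and $d(v)$ for the absolute values of the norms from $\IQ(\sqrt5)$ to $\IQ$ of $\det L$ and $h(v,v)$. Let $\calH(L,T)\subset\IB^n$ be the union of the hyperplanes $v^\perp$, for the nonzero $v\in L$ with $d(v)\le T$. Our first result is proved in Section~\ref{s_descent}.

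\begin{theorem}\label{th_main1}
There are absolute constants $T_0$ and $k_0$ with the following property. If $L$ is an integral Lorentzian lattice of rank $k\ge k_0$ with $d(L)\le 2^{k/4}$, then $\calH(L,T)$ is connected for every $T\ge T_0$.
\end{theorem}

Thus, for every torsion-free subgroup $\Gamma$ of finite index in $\SU(L)$, the divisor $\Gamma\backslash\calH(L,T_0)$ is connected and its fundamental group surjects onto $\Gamma$. Minkowski's theorem gives the same conclusion with $k^3$ in place of $T_0$ (Lemma~\ref{lem_start}). To remove the dependence on $k$ we lower the bound by a fixed factor, repeatedly. Each step takes place on ball quotient surfaces, where we use together the curves defined by short vectors of a lattice and those defined by short vectors of its dual. A curve of one kind meets a curve of the other kind only at right angles, and the divisor they form has positive square because of the inequality
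\begin{equation}\label{eq_rho}
\rho:=\frac{16\pi^4\log\frac{1+\sqrt5}{2}}{625\,\zeta_{\IQ(\zeta)}(2)}>1.07 .
\end{equation}
The tools on surfaces are prepared in Section~\ref{s_surfaces}.

In Section~\ref{s_generation} we turn to generators. Put $\varphi=\frac{1+\sqrt5}2$ and $L_n=\langle-\varphi\rangle\oplus\langle1\rangle^{\oplus n}$. For $m\ge3$ the principal congruence subgroup $\Gamma_n(m)\subset\SU(L_n)$ is torsion-free, so $X_n(m)=\Gamma_n(m)\backslash\IB^n$ is a smooth projective variety. For a Lorentzian sublattice $A\subset L_n$, let $\Gamma_A\subset\Gamma_n(m)$ be the subgroup acting trivially on $A^\perp$. It is the fundamental group of a compact totally geodesic submanifold $X_A$ immersed in~$X_n(m)$.

\begin{theorem}\label{th_main2}
For every $m\ge3$ there is a constant $C$ such that, for every $n$, the group $\Gamma_n(m)$ is generated by the subgroups $\Gamma_A$ for which $X_A$ has dimension and volume at most $C$.
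\end{theorem}

\begin{corollary}\label{cor_main3}
For every $m\ge3$ there is a constant $C$ such that, for every $n$, the group $\Gamma_n(m)$ is generated by its elements of translation length at most $C$. Equivalently, $X_n(m)$ becomes simply connected when a disc is attached to each closed geodesic of length at most $C$.
\end{corollary}

The constants are not effective, since they come from an equidistribution theorem.

\section{Hermitian lattices over the fifth cyclotomic integers}\label{s_lattices}

The symbol $\ll$ denotes an inequality up to an absolute constant.

\subsection{Lattices and mirrors}

Let $E=\IQ(\zeta)$ and $F=\IQ(\sqrt5)$. Fix embeddings $\sigma_1,\sigma_2\colon E\to\IC$ with $\sigma_1(\sqrt5)>0>\sigma_2(\sqrt5)$. The ring $\cO$ is principal, with units $\pm\zeta^a\varphi^b$, and every nonzero ideal of $\cO_F$ has a totally positive generator. The only prime of $\cO_F$ ramified in $E$ is $\kp=(\sqrt5)$, and $\kp\cO=\varpi^2\cO$ with $\varpi=\zeta-\zeta^{-1}$. We write $|\cdot|$ for the absolute norm of elements and ideals of $F$, and $\Nm$ for that of $E$. A subscript $\kq$ denotes completion at a prime $\kq$ of $\cO_F$.

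A \emph{lattice} is a free $\cO$-module $M$ of finite rank with an $E$-valued hermitian form $h$, linear in the first variable. We require $h$ to be positive definite at $\sigma_2$. At $\sigma_1$ it must be positive definite, and then $M$ is \emph{definite}, or have exactly one negative eigenvalue, and then $M$ is \emph{Lorentzian}. Every nonzero submodule is again a lattice. A \emph{plane} is a lattice of rank two, and a \emph{line} of $M$ is a primitive sublattice of rank one. We denote by $M^*$ the dual lattice, and we call $M$ \emph{integral} if $M\subset M^*$. We put $h(x)=h(x,x)$, $d(x)=|h(x)|$ and $d(M)=|\det M|$. A vector is \emph{positive} or \emph{negative} according to the sign of $\sigma_1h(x)$. It is a \emph{unit vector} if $h(x)=1$.

For $M$ Lorentzian, $\IB(M)$ is the ball of negative complex lines in $M\otimes_{\sigma_1}\IC$. We represent its points by vectors of norm $-1$, and normalize the metric so that $\cosh\dist(p,p')$ is the modulus of $h(p,p')$. Since $h$ is anisotropic, $\SU(M)$ acts cocompactly. A negative vector $x$ defines a point $[x]$, and a positive vector $x$ defines a \emph{mirror} $H_x=x^\perp\cap\IB(M)$. Two mirrors meet if and only if the two vectors span a definite lattice. Let $\cG(M,T)$ be the graph whose vertices are the positive $x\in M$ with $d(x)\le T$, two vertices being adjacent when their mirrors meet. It is connected if and only if $\calH(M,T)$ is.

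A point $p\in\IB(M)$ defines a positive definite form $h_p$ on $M\otimes_{\sigma_1}\IC$, obtained by changing the sign of $h$ on $\IC p$. For $A\subset M$, let $d_p(A)$ be the product of the determinants of $h_p$ and $\sigma_2h$ on $A$. Then $d(A)\le d_p(A)$, with equality for $A=M$, and
\begin{equation}\label{eq_cosh}
d_p(x)=d(x)\cosh 2r,
\end{equation}
where $r$ is the distance from $p$ to $H_x$ or to $[x]$. Hadamard's inequality gives $d_p(A+A')\le d_p(A)d_p(A')$ when $A\cap A'=0$, and the same holds for $d$ in a definite lattice. If $A$ is primitive in $M$, then
\begin{equation}\label{eq_dual}
d(A)=d(M)\,d(A^\perp\cap M^*),\qquad d_p(A)=d(M)\,d_p(A^\perp\cap M^*).
\end{equation}

Let $\ks(M)$ be the fractional ideal of $\cO$ generated by $h(M,M)$. The \emph{level} of a plane $P$ is the positive integer $\lev(P)=d(P)/\Nm\ks(P)$. It is unchanged when $h$ is rescaled, and up to rescaling there are finitely many planes of given level. We will use two ways of bounding it from below. First,
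\begin{equation}\label{eq_level}
d(x)^2/d(P)\in\lev(P)^{-1}\IZ\qquad\text{for all }x\in P.
\end{equation}
Second, if $P=\langle\alpha\rangle\oplus\langle\beta\rangle$ and the valuations of $\alpha$ and $\beta$ at a prime $\kq$ differ by $e$, then $\lev(P)\ge|\kq|^e$.

The \emph{residual rank} of an integral lattice $M$ is the largest integer $a$ such that every $M_\kq$ has a unimodular sublattice of rank $a$. It is at least $\rk M-\log_2d(M)$. It drops by at most two when $M$ is replaced by the orthogonal complement of a vector.

\subsection{Reduction and approximation}

Consider an $\cO$-module $P$ of rank two with a positive definite form at each of $\sigma_1,\sigma_2$. This covers definite planes, and planes equipped with $h_p$ and $\sigma_2h$; we write $d_p$ in both cases. By reduction theory $P$ has a basis with $d_p(e_1)d_p(e_2)\ll d_p(P)$. Moreover,
\begin{equation}\label{eq_count}
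\#\bigl\{\text{lines }\cO x\subset P:\ d_p(x)\le t\,d_p(P)^{1/2}\bigr\}\ \text{ is bounded in terms of }t.
\end{equation}
Indeed, if some line has $d_p(x)<t^{-1}d_p(P)^{1/2}$, then by Hadamard's inequality no other line is counted. Otherwise Mahler's compactness criterion applies.

\begin{lemma}\label{lem_local}
Let $M$ be Lorentzian of rank at least two, and let $a\in F$ be totally positive. Suppose that every $M_\kq$ contains a primitive vector $x_\kq$ with $h(x_\kq)=a$. Then $M$ contains a primitive vector $x$ with $h(x)=a$, as close as we wish to $x_\kq$ at finitely many primes. In particular, an integral Lorentzian lattice of residual rank at least two contains a unit vector.
\end{lemma}

\begin{proof}
By the Hasse principle $V=M\otimes E$ contains a vector $x_0$ of norm $a$. It is a primitive vector of $M_\kq$ for almost all $\kq$. By Witt's theorem $\SU(V_\kq)$ is transitive on the vectors of norm $a$. Since $\SU(V)$ is simply connected and noncompact at $\sigma_1$, it has strong approximation~\cite[Theorem~7.12]{PR}, and we take for $x$ a suitable translate of $x_0$. For the last assertion, a unimodular $\cO_\kq$-lattice of rank two represents $1$.
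\end{proof}

\begin{lemma}\label{lem_box}
Let $M$ be Lorentzian of rank $k$, let $p\in\IB(M)$, and let $q=c_1h_p+c_2\sigma_2h$ with $c_1,c_2>0$. Suppose that $M$ has a $\IZ$-basis $(e_i)$ with $q(e_i)\le A$. Given $x\in M$ and integers $N,b\ge1$, there is $z_0\in x+NM$ such that every vector $z$ of the \emph{box}
$$
\Bigl\{z_0+N\sum k_ie_i:\ k_i\in\IZ,\ 0\le k_i<b\Bigr\}
$$
is negative and satisfies $\dist([z],p)\le1$ and $c_1c_2\,d_p(z)\ll A^2(kNb)^4$.
\end{lemma}

\begin{proof}
Let $\xi\in M\otimes_\IZ\IR$ have $q$-length $100kNb\sqrt A$, be a multiple of $p$ at $\sigma_1$, and vanish at $\sigma_2$. Choose $z_0\in x+NM$ within $4kN\sqrt A$ of $\xi$. The whole box lies within $8kNb\sqrt A$ of $\xi$, and $c_1c_2d_p(z)\le q(z)^2$.
\end{proof}

Suppose that $M$ is integral of rank at most $k$, with $d(M)\le2^k$. Then $d_p(x)\ge1$ for all $x\ne0$ and all $p$. By Minkowski's second theorem, for $k$ large,
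\begin{equation}\label{eq_crude}
\text{Lemma~\ref{lem_box} applies at every point with }c_1=c_2=1,\ A=e^{k^2}.
\end{equation}

\begin{lemma}\label{lem_start}
Let $M$ be integral and Lorentzian of large rank $k$, with $d(M)\le2^k$. Then all unit vectors of $M$ lie in one component of $\cG(M,k^3)$.
\end{lemma}

\begin{proof}
For $p\in\IB(M)$ let $Q_p$ be the sum of $\sigma_2h$ and of the form obtained from $h_p$ by multiplying it by $2^k$ on $\IC p$. The covolume of $\cO$ in $\IC^2$ is $\sqrt{125}/4$, so that of $(M,Q_p)$ is at most $(11.2)^k$. By Minkowski's theorem the open sets $U_x=\{p:Q_p(x)<14k\}$, for $0\ne x\in M$, cover the ball.

Suppose that $x,x'$ are independent and that $U_x$ meets $U_{x'}$. Their Gram matrix has eigenvalues in $(-28k\,2^{-k},28k)$ at $\sigma_1$, and determinant less than $(14k)^2$ at $\sigma_2$. Its determinant is a nonzero algebraic integer, so for $k$ large there is no negative eigenvalue. In the same way $x$ is positive whenever $U_x\neq\emptyset$, and then $d(x)\le k^3$. Hence these vectors span a connected subgraph. It contains every unit vector $e$, because $H_e\subset U_e$.
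\end{proof}

\section{Geodesic curves on ball quotient surfaces}\label{s_surfaces}

Let $\lambda$ be the first Chern form of the tautological line bundle on the ball. On a complex geodesic, a disc of radius $r$ has $\lambda$-area $\sinh^2r$. The normal bundle of a complex geodesic in $\IB^2$ has Chern form $-\lambda$. Consider a discrete weighted set of points in a complex geodesic, invariant under a torsion-free cocompact group. Its \emph{density} is the total weight in the quotient divided by the $\lambda$-area of the quotient. This does not change on passing to a subgroup of finite index.

\subsection{Special points on a curve}

Let $P$ be a Lorentzian plane. Each line $\cO x\subset P$ defines a point of $\IB(P)$, namely $H_x$ or $[x]$. We define measures $\mu_P^+$ and $\mu_P^-$ on $(0,\infty)$ as follows: $\mu^\pm_P(J)$ is the density of the positive, respectively negative, lines with $d(x)/d(P)^{1/2}\in J$. The idea of computing intersections of geodesic curves by equidistribution appears in M\"oller--Toledo~\cite{MT}.

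\begin{proposition}\label{prop_equi}
As $\lev(P)\to\infty$, both $\mu_P^+$ and $\mu_P^-$ converge to $\rho\,t\,dt$, weakly on compact subsets of $(0,\infty)$. The constant $\rho$ satisfies~\eqref{eq_rho}.
\end{proposition}

\begin{proof}
Let $G=\SL_2(\IC)^2$, $Y=G/\SL_2(\cO)$ and $H=\SU(1,1)\times\SU(2)$. Choose a basis of $P$, and rescale $\sigma_1h$ and $\sigma_2h$ so that their determinants are $-1$ and $1$. Then $P$ defines a compact $H$-orbit in $Y$, with invariant probability measure $\nu_P$. As $\SU(P)$ is dense in $\SU(2)$, this measure is ergodic under $\SU(1,1)$, hence under a unipotent one-parameter subgroup.

For the lines $\cO x\subset P$, the discs $\{p:d_p(x)<d(P)^{1/2}\}$ are disjoint. By~\eqref{eq_cosh}, the part of such a disc where $d_p(x)<\epsilon\,d(P)^{1/2}$ has relative area at most $\epsilon$. So the family $(\nu_P)$ is tight.

Let $\nu$ be a limit of measures $\nu_{P_i}$ with $\lev(P_i)\to\infty$, and let $H'\supset H$ be its stabilizer. By Mozes--Shah~\cite[Theorem~1.1]{MS}, the support of $\nu$ is an orbit $H'y$, and there are $g_i\to1$ with $g_iy\in\operatorname{supp}\nu_{P_i}\subset g_iH'y$ for $i$ large. The $H$-module $\operatorname{Lie}(G)/\kh$, where $\kh=\operatorname{Lie}(H)$, is the sum of two inequivalent irreducible modules. Hence either $\operatorname{Lie}(H')=\kh$, or $H'$ contains a factor $\SL_2(\IC)$. In the first case $g_i$ normalizes $\kh$, so $g_i\in H$ for $i$ large. The $P_i$ are then isometric up to rescaling, which is absurd. In the second case $H'y$ is dense, because $\SL_2(\cO)$ is an irreducible lattice. So $\nu$ is the Haar measure.

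Let $\psi\in C_c(0,\infty)$ and $\chi\in C_c[0,\infty)$. The sum of $\psi(d(x)/d(P)^{1/2})\chi(\dist(p,H_x))$ over the positive lines extends to a continuous function on $Y$, which is bounded by~\eqref{eq_count}. Its integral for $\nu_P$ is $\mu_P^+(\psi)\int\chi\,\lambda$. Its Haar integral is given by the mean value theorem of Siegel and Weil (\cite{Weil}, see also~\cite{Kim}): on average, primitive vectors are distributed in $\IC^2\times\IC^2$ as Lebesgue measure divided by $\frac{125}{16}\zeta_E(2)$.

Let $n_1,n_2>0$ be the two norms of a positive vector and let $\alpha=\sinh^2\dist(p,H_x)$. Lebesgue measure pushes forward to $\pi^4n_1n_2\,dn_1\,dn_2\,d\alpha$, and $d\alpha$ is the $\lambda$-area. Put $t=n_1n_2$, so that $dn_1\,dn_2=dt\,d\log n_1$. The unit $\varphi$ translates $\log n_1$ by $2\log\varphi$, and there are ten roots of unity. Dividing by the units gives
$$
\frac{16}{125\,\zeta_E(2)}\cdot\pi^4\cdot\frac{2\log\varphi}{10}\;t\,dt=\rho\,t\,dt.
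$$
The computation for negative lines is the same.

Apart from one prime of norm $5$ and one of norm $16$, the primes of $\cO$ have norms $10j+1$ with $j\ge1$, and at most four have the same norm. Therefore
$$
\zeta_E(2)\le\frac{25}{24}\exp\Bigl(\frac1{255}+\sum_{j\ge1}\frac4{100j^2}\Bigr)<1.12 .
$$
Since $16\pi^4\log\varphi/625>1.199$, we get $\rho>1.07$.
\end{proof}

The limit has no atoms. So the convergence is uniform over the subintervals of a compact interval, and the masses of single points of that interval tend to zero uniformly. Also, each $\mu_P^-$ has infinite total mass, and there are finitely many such measures of bounded level. Hence there is an absolute constant $Z\ge1$ with
\begin{equation}\label{eq_Z}
\mu_P^-([Z^{-1},Z])>1\qquad\text{for every Lorentzian plane }P.
\end{equation}

\subsection{A connectedness criterion}

Let $S$ be Lorentzian of rank three. Let $\cF$ be a union of finitely many $\SU(S)$-orbits of mirrors in $\IB(S)$, with an invariant weight function $w\colon\cF\to\IR_{>0}$. A \emph{crossing} is an unordered pair of distinct members of $\cF$ which meet. Suppose that the crossings are divided into \emph{good} and \emph{bad} ones, in an invariant way. For $C\in\cF$, let $g(C)$ be the density on $C$ of the good crossings $\{C,C'\}$, counted with weight $w(C')$. Define $b(C)$ in the same way with the bad crossings.

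\begin{lemma}\label{lem_hodge}
If $g(C)>w(C)+b(C)$ for all $C\in\cF$, then any two members of $\cF$ are joined by a sequence of good crossings.
\end{lemma}

\begin{proof}
After a small perturbation and a rescaling, $w$ takes integer values. Let $\Gamma\subset\SU(S)$ be torsion-free of finite index. Let $\cA\subset\cF$ be a component of the graph of good crossings, with stabilizer $\Gamma_\cA$ in $\Gamma$. This group has finitely many orbits on $\cA$ and contains the stabilizer of each $C\in\cA$. So $\sum_{C\in\cA}w(C)C$ descends to a compact connected divisor $D_\cA$ on $U=\Gamma_\cA\backslash\IB(S)$. Distinct complex geodesics meet transversally, and their normal bundles have Chern form $-\lambda$. On the image $\bar C$ of $C\in\cA$ we therefore have
$$
D_\cA\cdot\bar C\ge(g(C)-w(C))\,\lambda\cdot\bar C>b(C)\,\lambda\cdot\bar C\ge0 .
$$
We now use Nori's weak Lefschetz theorem~\cite{Nori}: if a connected complex manifold $U$ maps by a local isomorphism to a smooth projective surface $X$, and contains a compact connected effective divisor $D$ with $\cO_U(D)|_D$ ample, then the image of $\pi_1(U)$ has finite index in $\pi_1(X)$. It shows that $\Gamma_\cA$ has finite index in $\Gamma$.

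Suppose that $\cA'$ is another component, and work on the projective surface $(\Gamma_\cA\cap\Gamma_{\cA'})\backslash\IB(S)$. The divisors $D_\cA$ and $D_{\cA'}$ meet only through bad crossings. The inequality above shows that $D_\cA^2$ and $D_{\cA'}^2$ both exceed $D_\cA\cdot D_{\cA'}\ge0$. This contradicts the Hodge index theorem.
\end{proof}

\subsection{The thick part}

Let $S$ be Lorentzian of rank three and put $D=d(S)$. In the spirit of reduction theory by semistability~\cite{Grayson}, define
$$
\Phi(p)=\min_A\ d_p(A)/D^{\rk A/3},
$$
where $A$ runs over the primitive sublattices of rank one or two. Locally, $\Phi$ is the minimum of finitely many of these functions.

\begin{lemma}\label{lem_thick}
For $t_0<1$, any two points of $\{\Phi>t_0\}$ are joined by a path in this set.
\end{lemma}

\begin{proof}
Suppose that $\Phi(p)=t<1$. Two different lines cannot both attain the minimum, since their span would give a value at most $t^2$. By~\eqref{eq_dual}, the same holds for planes. If a line and a plane both attain it, the plane contains the line, since otherwise $1\le t^2$. Thus the minimum is attained by at most one line of $S$ and at most one line of $S^*$, and these are orthogonal.

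Complete them to an orthogonal basis of $S\otimes E$. It gives coordinates $(\xi_1,\xi_2)\in\IC^2$ on $\IB(S)$, where $x_i=\xi_i\bar\xi_i$ is the $\sinh^2$ of the distance to the $i$-th coordinate mirror. By~\eqref{eq_cosh}, near $p$ the set $\{\Phi>t\}$ is defined by asking one or two of $x_1$, $x_2$, $x_1+x_2$ to exceed their values at $p$. Polar coordinates show that $p$ is in the closure of this set, and has small neighbourhoods which meet it in a connected set.

Now take $p_1,p_2\in\{\Phi>t_0\}$. Let $t$ be the supremum of the $t'\le t_0$ such that $p_1,p_2$ lie in one component of $\{\Phi>t'\}$. By the above, each point of $\{\Phi\ge t\}$ is adherent to exactly one component of $\{\Phi>t\}$, and this component is a locally constant function of the point. By cocompactness it is uniformly so, and it extends to a locally constant function on $\{\Phi>t-\epsilon\}$ for some $\epsilon>0$. Hence $p_1$ and $p_2$ are joined by a path in $\{\Phi>t\}$. The path is compact, so $t=t_0$.
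\end{proof}

\begin{lemma}\label{lem_chain}
Let $y,y'\in S$ be primitive positive vectors with $d(y),d(y')\le D^{1/3}$. There are points $p_1,\dots,p_a\in\IB(S)$ with the following property. For any $N,b\ge1$ and any class modulo $NS$, Lemma~\ref{lem_box} provides a box at each $p_j$. If $z_j$ is chosen in such a box, then
$$
d(z_j)\ll(Nb)^4D^{1/3},\qquad D^{2/3}\ll d(W)\ll(Nb)^8D^{2/3},
$$
for every plane $W$ spanned by two independent consecutive terms of $y,z_1,\dots,z_a,y'$.
\end{lemma}

\begin{proof}
Choose $r$ with $d(y)\cosh2r=D^{1/3}$. Move each point $p_0\in H_y$ by a distance $r$ in a normal direction, continuously in $p_0$, to a point $p$. Then $d_p(y)=D^{1/3}$, and $P=y^\perp\cap S^*$ has $d_p(P)=D^{-2/3}$. For the lines $\cO v\subset P$, the open sets $\{p_0:d_p(v)<D^{-1/3}\}$ are disjoint and bounded, so they do not cover $H_y$. Take $p_0$ outside all of them. Then every plane of $S$ containing $y$ has $d_p\ge D^{2/3}$, so every nonzero vector has $d_p\ge D^{1/3}$. By reduction theory $\Phi(p)>c$ for an absolute constant $c\in(0,1)$.

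Let $p_1$ be this point and $p_a$ the corresponding point for $y'$. By Lemma~\ref{lem_thick} we can join them by points $p_j$ with $\Phi(p_j)>c$, at consecutive distances at most $1$. At $p_j$, choose $c_1,c_2$ so that $c_1h_{p_j}$ and $c_2\sigma_2h$ have determinant one. Then $c_1c_2=D^{-1/3}$, and Lemma~\ref{lem_box} applies with $A\ll1$. The upper bounds follow by Hadamard's inequality. Finally, if $z_j\in W$ then $\IB(W)$ passes within distance $1$ of $p_j$. By~\eqref{eq_cosh} and~\eqref{eq_dual}, $d(W)\ge d_{p_j}(W)/\cosh2\gg D^{2/3}$.
\end{proof}

\section{Descent}\label{s_descent}

We fix $\theta=0.99$ and $I=[0.02,0.98]$. Let $M$ be an integral Lorentzian lattice and let $T\geq 1$. A positive vector $f\in M$ is \emph{long} if $\theta T<d(f)\le T$. Our task is to remove the long vectors from $\cG(M,T)$ without disconnecting it.

Let $S$ be Lorentzian of rank three. For primitive positive vectors $u\in S$ and $v\in S^*$ we put $P_u=u^\perp\cap S^*$ and $W_v=v^\perp\cap S$. These are Lorentzian planes, and
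$$
d(P_u)=d(u)/d(S),\qquad d(W_v)=d(S)\,d(v).
$$
We say that $u$ is \emph{$B$-regular in $S$} if it is primitive and positive, $d(u)\in TI$ and $\lev(P_u)\ge B$.

\subsection{Two lemmas on levels}

\begin{lemma}\label{lem_common}
Given $K$ and $B$, there are $\eta>0$ and $B^\sharp$ with the following property. Let $f$ be long. Let $W_1,W_2$ be planes orthogonal to $f$ with $d(W_i)\ge T^2/K$, and let $z$ be a negative vector, primitive in both, with $d(z)\le KT$. If $d(z)<\eta T$ or $\lev(\cO z\oplus\cO f)\ge B^\sharp$, then some vector is $B$-regular in both $W_1\oplus\cO f$ and $W_2\oplus\cO f$.
\end{lemma}

\begin{proof}
Put $Q=\cO z\oplus\cO f$ and $S_i=W_i\oplus\cO f$. Let $u\in Q$ be primitive and positive with $d(u)\in TI$. Apply~\eqref{eq_level} to a generator of $Q^\perp\cap S_i^*\subset P_u$. If $u$ is not $B$-regular in $S_i$, the rational number $d(Q)^2/(d(S_i)d(u))$ has denominator less than $B$. This number is bounded in terms of $K$. So the number of excluded values of $d(u)$ is bounded in terms of $K$ and $B$, and it is enough to find more values than that.

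Suppose that $d(z)<\eta T$. Multiplying $z$ by a unit, we may assume that the absolute values $r_1,r_2$ of the two real embeddings of $h(z)/h(f)$ are $\ll\eta^{1/2}$. For $c\in\cO$ the vector $u=f+cz$ is primitive. It is positive when $r_1\sigma_1(c\bar c)<1$, and then
$$
d(u)/d(f)=(1-r_1\sigma_1(c\bar c))(1+r_2\sigma_2(c\bar c)).
$$
These values become dense in $(0,1)$ as $\eta\to0$. This fixes $\eta$. If $\eta T\le d(z)\le KT$ and $\lev(Q)$ is large, there are enough values by Proposition~\ref{prop_equi}.
\end{proof}

\begin{lemma}\label{lem_far}
Given $K,B,R$, there is $c>0$ with the following property. Let $S$ be Lorentzian of rank three and let $\tau>0$ satisfy $K^{-1}\le d(S)/\tau^3\le K$. Let $v\in S^*$ and $u_1,u_2\in W_v$ be primitive and positive, with $d(v)\in\tau^{-1}I$ and $d(u_i)\in\tau I$. Suppose that $W_v,P_{u_1},P_{u_2}$ have level at most $B$, and that $H_{u_1},H_{u_2}$ meet $H_v$ in distinct points at distance at most $R$. Then $\Nm\ks(S)\ge c\tau^2$ and $\Nm\ks(S^*)\ge c\tau^{-2}$.
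\end{lemma}

\begin{proof}
In this proof, bounded means bounded in terms of $K,B,R$. Call an element or subset of $E$ \emph{controlled} if it lies in $j^{-1}\cO$ for a bounded integer $j\ge1$. For $x$ in a plane $P$, the index of $h(x)\cO$ in $\ks(P)$ is $\lev(P)d(x)^2/d(P)$. Hence $\ks(W_v)/h(u_1)$ and $\ks(P_{u_i})/h(v)$ are controlled.

By~\eqref{eq_cosh} and Hadamard's inequality, $\cO u_1+\cO u_2$ has bounded index in $W_v$. The plane $P_{u_i}$ is the inverse image of $u_i^\perp\cap W_v^*$ under the surjection $S^*\to W_v^*$. So $P_{u_1}+P_{u_2}$ has bounded index in $S^*$, and $h(S^*,v)/h(v)$ is controlled. Thus $x=jv/h(v)$ lies in $S$ for a bounded integer $j\geq 1$. Since $h(x,v)=j$, we have
$$
jS\subset W_v\oplus\cO x\subset S,\qquad jW_v^*\subset S^*.
$$
Let $y$ generate $u_1^\perp\cap W_v^*$. Then $jy\in P_{u_1}$, so $h(y)/h(v)$ is controlled. Up to a unit, $h(y)=h(u_1)/\det W_v$. As $\det W_v/h(u_1)^2$ is controlled, so is $1/(h(u_1)h(v))$, and hence so is $h(x)/h(u_1)$.

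The Gram matrix of $S$ divided by $h(u_1)$ therefore has controlled entries. Its determinant has bounded norm, so its inverse also has controlled entries. Both inequalities follow.
\end{proof}

\subsection{Surfaces of small determinant}

The next proposition is the step where~\eqref{eq_rho} is used.

\begin{proposition}\label{prop_small}
There are absolute constants $\varepsilon>0$ and $B_0,B_1,\dots$ with the following property. Let $f_0,\dots,f_j\in M$ be pairwise orthogonal long vectors. Let $W\subset M$ be a Lorentzian plane orthogonal to them, and put $S=W\oplus\cO f_0$. Assume that
$$
d(W)\le(0.98)^{-j}\varepsilon T^2,\qquad \Nm\ks(S)\le T^2/B_j.
$$
Then the $B_j$-regular vectors of $S$ lie in one component of $\cG(M,\theta T)$.
\end{proposition}

\begin{proof}
Put $D=d(S)$.

\emph{The case $d(W)\le\varepsilon T^2$.} Here $D\le\varepsilon T^3$. Let $a_0=Z^{-1}(D/T)^{1/2}$, with $Z$ as in~\eqref{eq_Z}. Let $\cF$ consist of the mirrors of the primitive positive $u\in S$ with $a_0\le d(u)\le0.98T$. Give them weight one and declare all crossings good.

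Take such a vector $u$ and put $a=d(u)$. Let $\cO x\subset P_u$ be a negative line with $t=d(x)/d(P_u)^{1/2}\in[Z^{-1},Z]$. The definite plane $Q=x^\perp\cap S$ contains $u$, and $d(Q)=t(aD)^{1/2}$. Take a reduced basis of $Q$. Let $u'$ be its shorter vector if this is independent of $u$, and the other vector otherwise. Then
$$
a_0\le d(Q)/a\le d(u')\ll\max\bigl(d(Q)/a,\,d(Q)^{1/2}\bigr)\le Z^{3/2}\varepsilon^{1/4}T.
$$
We fix $\varepsilon$ so small that this forces $H_{u'}\in\cF$ and that $a_0\le0.02T$. The mirror $H_{u'}$ crosses $H_u$ at $[x]$, so $g(H_u)>1$ by~\eqref{eq_Z}. Lemma~\ref{lem_hodge} shows that all primitive positive $u\in S$ with $d(u)\in TI$ lie in one component of $\cG(M,\theta T)$. This settles the case $j=0$.

\emph{The induction step.} We may now assume $d(W)>\varepsilon T^2$. Then $D/T^3$ stays in a compact subset of $(0,\infty)$ depending only on $j$. All constants below may depend on $j$. Put $B=B_{j-1}$.

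Call a mirror \emph{primal} if it is $H_u$, with $u$ primitive in $S$ and $d(u)\in TI$. Call it \emph{dual} if it is $H_v$, with $v$ primitive in $S^*$ and $d(v)\in T^{-1}I$. Its level is by definition that of $P_u$ or of $W_v$. If $H_u$ and $H_v$ meet, the Cauchy--Schwarz inequality at both places gives $\Nm h(u,v)\le d(u)d(v)<1$, so $h(u,v)=0$. Hence no mirror is of both kinds. The dual mirrors crossing $H_u$ come from the positive lines of $P_u$, and the primal mirrors crossing $H_v$ come from those of $W_v$. Define
$$
w(H_u)=\frac{D}{T^2d(u)},\qquad w(H_v)=\frac1{T\,d(v)}.
$$
These weights are bounded above and below. By Proposition~\ref{prop_equi}, when the level of a mirror is large, the weighted density on it of the mirrors of the other kind is close to
$$
\int_{T^{-1}I}\frac1{Ts}\cdot\frac{\rho s\,ds}{d(P_u)}=0.96\rho\,w(H_u),\qquad\text{or}\qquad
\int_{TI}\frac{D}{T^2s}\cdot\frac{\rho s\,ds}{d(W_v)}=0.96\rho\,w(H_v).
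$$
Since $0.96\rho>1.027$, we obtain:
\begin{enumerate}
\item[(a)] on a mirror $C$ of large level, the mirrors of the other kind have weighted density at least $1.02\,w(C)$.
\end{enumerate}

For a dual mirror put $S_v=W_v\oplus\cO f_1$. We declare good:
\begin{itemize}
\item every crossing of two primal mirrors;
\item a crossing of $H_u$ and $H_v$, if $u$ is $B$-regular in $S_v$;
\item a crossing of $H_v$ and $H_{v'}$, if some vector is $B$-regular in both $S_v$ and $S_{v'}$.
\end{itemize}
These conditions are invariant under $\SU(S)$, acting trivially on $f_1$.

Suppose that a crossing of $H_u$ and $H_v$ is bad. Apply~\eqref{eq_level} to the vector $f_1/h(f_1)$ of $u^\perp\cap S_v^*$. The bounded number $d(W_v)/(d(u)d(f_1))$ then has denominator less than $B$. So when one of $u,v$ is fixed, $d$ takes a bounded number of values on the other.

Suppose that $H_v$ and $H_{v'}$ cross, and let $z$ generate $W_v\cap W_{v'}$. By~\eqref{eq_dual}, $d(z)\le D\,d(v)d(v')\le D/T^2$. If the crossing is bad, Lemma~\ref{lem_common} gives $d(z)\ge\eta T$ and $\lev(\cO z\oplus\cO f_1)<B^\sharp$. By~\eqref{eq_level}, $d(z)/d(f_1)$ then lies in a fixed finite set. By~\eqref{eq_count} applied to $z^\perp\cap S^*$, the number of dual mirrors through such a point $[z]$ is bounded.

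In both cases the bad crossings on a mirror are accounted for, with bounded multiplicity, by a bounded number of atoms of $\mu^+$ or $\mu^-$ in a compact interval. So:
\begin{enumerate}
\item[(b)] on a mirror $C$ of large level, the bad crossings have weighted density at most $0.005\,w(C)$.
\end{enumerate}

Choose $B'$ such that (a) and (b) hold in level at least $B'$, and such that $\lev(W_v)\ge B'$ implies $\Nm\ks(S_v)\le T^2/B$. The latter is possible because $\Nm\ks(S_v)\le d(W_v)/\lev(W_v)$. Let $\cF$ be the set of primal and dual mirrors of level at least $B'$. We claim that if $B_j\ge B'$ is large enough, then:
\begin{enumerate}
\item[(c)] on any $C\in\cF$, the mirrors of the other kind and of level less than $B'$ have weighted density at most $0.005\,w(C)$.
\end{enumerate}
Indeed, let $h(u,v)=0$. By~\eqref{eq_level}, if $\lev(P_u)<B'$ then $D\,d(v)^2/d(u)$ lies in a fixed finite set. If $\lev(W_v)<B'$, the same holds for $d(u)^2/(D\,d(v))$. So (c) follows from Proposition~\ref{prop_equi} when the level of $C$ exceeds some constant $B''\ge B'$. For the remaining $C$ we apply Lemma~\ref{lem_far} to $(S,T)$ or to $(S^*,T^{-1})$. Given $R$, if $B_j$ is large, the hypothesis on $\ks(S)$ forces the points in question to be at mutual distances greater than $R$. Their density is then at most $1/\sinh^2(R/2)$. Taking $R$ large proves~(c).

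By (a), (b) and (c), every $C\in\cF$ satisfies $g(C)\ge1.01\,w(C)>w(C)+b(C)$. So $\cF$ is connected by good crossings, by Lemma~\ref{lem_hodge}. To $H_u\in\cF$ we attach the component of $u$ in $\cG(M,\theta T)$. For $H_v\in\cF$, the plane $W_v$ is orthogonal to $f_1,\dots,f_j$ and $d(W_v)\le0.98\,d(W)$, so the induction hypothesis applies to $S_v$. This lattice has $B$-regular vectors because $H_v$ has good crossings, and we attach their component to $H_v$. The two mirrors of a good crossing receive the same component. Since the mirrors of the $B_j$-regular vectors belong to $\cF$, the proof is complete.
\end{proof}

\subsection{Lowering the determinant}

We now reduce to the situation of Proposition~\ref{prop_small}, using only a logarithmic number of long vectors.

\begin{proposition}\label{prop_link}
There are absolute constants $T_0$ and $c$ such that the following holds for $k$ large and $T_0\le T\le2k^3$. Suppose that $\rk M\le k$, and let $M'\subset M$ be the orthogonal complement of $\lceil c\log k\rceil$ pairwise orthogonal long vectors. If $d(M')\le2^k$ and $M'$ has residual rank at least $8$, then all unit vectors of $M'$ lie in one component of $\cG(M,\theta T)$.
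\end{proposition}

\begin{proof}
Name the long vectors $f_0,\dots,f_J,g_1,\dots,g_r$, where the absolute constant $J$ is chosen at the end. Let $\kr^e$ be a prime power of largest norm dividing $h(f_0)$. Its norm tends to infinity with $T$. Let $\kl\ne\kr$ be one of the two primes of $\cO_F$ of norm $11$; it splits in $E$. For each $s$ choose a prime $\kq_s$ dividing $h(g_s)$. Remove from the ideal $(h(g_s))$ all its factors $\kp,\kr,\kq_s$, which leaves an ideal of norm at most $T/4$. Multiply this ideal by a power of $\kl$ so that its norm lies in $(T/22,T/2]$, and let $a_s$ be a totally positive generator of the result.

Fix two unit vectors of $M'$. For $0\le s\le r$, an \emph{$s$-chain of size $\delta$} is a sequence $x_0,\dots,x_l$ of vectors of $M$, orthogonal to $f_0,\dots,f_J,g_1,\dots,g_s$, whose ends are multiples of the two unit vectors, and such that the $W_i=\cO x_{i-1}+\cO x_i$ are planes satisfying the following conditions.
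\begin{enumerate}
\item[(i)] No two consecutive terms are positive, and each positive term satisfies $T/22<d(x_i)\le T/2$.
\item[(ii)] All $h(x_i)$ and $\det W_i$ are prime to $\kr$, and the quadratic planes $W_i/\varpi W_i$ over $\IF_5$ are anisotropic.
\item[(iii)] If $x_i$ is negative, then $h(x_i)$ is prime to $\kl\kq_1\cdots\kq_s$. If moreover $s\ge1$, then $a_sh(x_i)$ is a square modulo $\kp$.
\item[(iv)] $T^2\le d(W_i)\le \exp(\delta)T^2$ and $d(x_i)\le \exp(\delta)T$.
\end{enumerate}

We use two facts about finite fields. An anisotropic plane over $\IF_5$ has three lines in each square class. Modulo a prime $\kq\ne\kp$, a nonzero hermitian form vanishes on less than a third of all vectors. To see the second fact, restrict the form to the affine lines in the direction of an anisotropic vector. With $q=|\kq|$, the proportion of zeros is at most $(q+1)/q^2$ if $\kq$ is inert, where $q\ge4$, and at most $2/q$ if $\kq$ is split, where $q\ge11$.

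\emph{There is an $r$-chain of size $\ll k^2$.} We obtain the ends $x_0,x_l$ by multiplying the unit vectors by a power of a prime element of $\cO$ above $\kl$. Choose $x,x'\in M'$ satisfying the congruence conditions of (ii) and (iii), for the pairs $(x_0,x)$, $(x,x')$ and $(x,x_l)$. At primes other than $\kp$ this is possible by the second fact. At $\kp$, the residual rank allows us to prescribe the norm of a vector and its products with two vectors that are independent modulo the radical, and any two nonzero norms occur in a basis of an anisotropic plane. (If $x_0,x_l$ are proportional modulo the radical, their two conditions coincide.)

Join $H_{x_0}$ to $H_{x_l}$ in $\IB(M')$ by an odd number of points at consecutive distances at most $1$. Let $N\le55\,T^{r+1}$ be the product of the rational primes below $\kp,\kr,\kl,\kq_1,\dots,\kq_r$. By~\eqref{eq_crude} there are negative vectors near these points, congruent alternately to $x$ and $x'$ modulo $N$, with $\log d_p\ll k^2$. Multiply them by a prime number between $T$ and $2^{r+4}T$ which does not divide $N$. This ensures the lower bound in (iv).

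\emph{An $s$-chain of size $\delta$, with $s\ge1$, yields an $(s-1)$-chain of size $\frac23\delta+O(s^2)$.} If $x_i$ is positive, put $y_i=x_i$. If $x_i$ is negative, Lemma~\ref{lem_local} gives a primitive $y_i\in\cO x_i\oplus\cO g_s$ with $h(y_i)=a_s$, congruent to a multiple of $x_i$ modulo $\varpi$. The local solutions are as follows. At $\kl$ take $\gamma x_i+g_s$ for suitable $\gamma$, using that every local integer is a norm there. At the other primes among $\kp,\kr,\kq_s$ take a unit multiple of $x_i$, using (ii) and (iii). At all remaining primes take a unit multiple of $g_s$.

Put $S=W_i\oplus\cO g_s$ and $D=d(S)$, so that $\theta T^3\le D\le \exp(\delta)T^3$. The vectors $y_{i-1},y_i$ are primitive in $S$, and Lemma~\ref{lem_chain} applies to them. We choose the $z_j$ in turn. Write $z^-$ for the term preceding $z=z_j$, and impose these conditions.
\begin{itemize}
\item At $\kp$: the reduction of $z$ modulo $\varpi S$ spans a line of $W_i/\varpi W_i$ which is different from the lines of $z^-$ and $y_i$, and has the square class required by~(iii).
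\item At $\kr$, if $\kr\ne\kp$: the norm $h(z)$ and the Gram determinants of $(z^-,z)$ and $(y_i,z)$ are units. These are three hermitian forms in $z$, nonzero modulo $\kr$ by (ii).
\item At the other primes among $\kl,\kq_1,\dots,\kq_{s-1}$: the norm $h(z)$ is a unit. This is possible because one of $x_{i-1},x_i$ is negative.
\end{itemize}
Each condition can be met, and at most $\nu=s+2$ primes are involved. Put $b=7\nu$, and let $N\le b^\nu$ be the product of their residue characteristics that are at most $b$. We meet the conditions in these characteristics by choosing the class of $z$ modulo $N$. At each other prime, the condition is that a nonzero polynomial of degree at most $6$ in the coordinates $k_i$ of the box does not vanish. By the Schwartz--Zippel lemma it fails on a proportion at most $6/b$ of the box. So some $z$ in the box meets all the conditions.

Finally multiply the $z_j$ by a prime number between $\kappa$ and $2^{\nu+1}\kappa$, different from these residue characteristics, where $\kappa$ is a large absolute constant. By Lemma~\ref{lem_chain}, the new planes satisfy $T^2\le d(W)\le \exp(O(s^2))D^{2/3}$, and $d(z_j)\le \exp(O(s^2))D^{1/3}$. Concatenating over $i$ gives the required chain.

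\emph{Conclusion.} The series $\sum s^2(2/3)^s$ converges. So, for $c$ large, we reach a $0$-chain whose size $\delta_0$ is an absolute constant. Choose $J$ with $(0.98)^{-J}\varepsilon\ge \exp(\delta_0)$, and put $S_i=W_i\oplus\cO f_0$. By (ii), $\Nm\ks(S_i)\le(T/|\kr|^e)^2$. So Proposition~\ref{prop_small} applies to every $S_i$ when $T_0$ is large.

Let $x$ be one of $x_{i-1},x_i$. If $x$ is positive, then $x^\perp\cap S_i^*$ is an orthogonal sum of two lines whose norms have valuations $0$ and $-e$ at $\kr$. So $x$ is $B_J$-regular in $S_i$. If $x$ is negative, then $\lev(\cO x\oplus\cO f_0)\ge|\kr|^e$, and Lemma~\ref{lem_common} applies. In both cases two consecutive lattices $S_i$ share a $B_J$-regular vector. Hence $x_0$ and $x_l$ lie in one component of $\cG(M,\theta T)$, and so do the two unit vectors.
\end{proof}

\subsection{Proof of Theorem~\ref{th_main1}}

We take $T_0$ to be an integer, at least $5$. Put $T_i=\theta^{-i}T_0$ and $r=\lceil c\log k\rceil$. Let $i_1\ll\log k$ be the first index with $T_{i_1}\ge k^3$. Say that $M\subset L$ has \emph{depth} $j$ if it is the orthogonal complement of $j$ pairwise orthogonal positive vectors with $d\le2k^3$. By~\eqref{eq_dual}, $d(M)\le(2k^3)^jd(L)$. For $k$ large and $j\le i_1r$, we thus have $d(M)\le2^{k/3}$, and $M$ has residual rank at least $k/2$.

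By Lemma~\ref{lem_local}, any two positive vectors of such an $M$ whose mirrors meet are orthogonal to a common unit vector. In particular, for $T\geq 1$, the graph $\cG(M,T)$ is connected as soon as the unit vectors lie in one component. So it is enough to treat $T=T_0$.

We prove by descending induction on $i$ that $\cG(M,T_i)$ is connected for all $M$ of depth at most $ir$. For $i=i_1$ this is Lemma~\ref{lem_start}. Assume it for $i\ge1$, put $T=T_i$, and let $M$ have depth at most $(i-1)r$. We show by descending induction on $j\le r$ that:
\begin{quote}
if $M'\subset M$ is the orthogonal complement of $j$ pairwise orthogonal long vectors, then the unit vectors of $M'$ lie in one component of $\cG(M,\theta T)$.
\end{quote}
For $j=r$ this is Proposition~\ref{prop_link}. For $j<r$, join two unit vectors of $M'$ by a path $v_0,\dots,v_l$ in the connected graph $\cG(M',T)$. Choose a unit vector $e_a\in M'$ orthogonal to $v_a$ and $v_{a+1}$. If $v_a$ is not long, then $e_{a-1}$ and $e_a$ are both adjacent to it in $\cG(M,\theta T)$. If $v_a$ is long, they lie in one component by the statement for $j+1$. Also $v_0$ is adjacent to $e_0$, and $v_l$ to $e_{l-1}$. This proves the statement for $j$.

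The case $j=0$ says that $\cG(M,T_{i-1})$ is connected. The case $i=0$ is the theorem. \qed

\section{Generation by short elements}\label{s_generation}

Fix $m\ge3$. In this section, constants may depend on $m$ but not on $n$. Put $L=L_n$ and $N=4m\cdot T_0!$, and let $e_0$ be the last basis vector of $L$. Call a vector of $L$ \emph{marked} if it is congruent to $e_0$ modulo $NL$. If $x$ is marked and $\kq$ divides $N$, then $h(\gamma x)=1$ for some $\gamma\in1+N\cO_\kq$. Indeed the norm maps $1+N\cO_\kq$ onto $1+N\cO_{F,\kq}$.

For $Y\geq 1$, let $\Gamma^Y$ be the subgroup generated by the $\Gamma_A$, where $A$ runs over the primitive Lorentzian sublattices of rank four with $d(A)\le Y$.

\begin{lemma}\label{lem_move}
Let $S\subset L$ be Lorentzian of rank three, and let $f\in L$ be a positive vector orthogonal to $S$ with $d(f)\le T_0$. Let $A$ be the saturation of $S\oplus\cO f$. Then any two marked unit vectors $y,y'\in S$ lie in one orbit of $\Gamma_A$.
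\end{lemma}

\begin{proof}
We first find, for each $\kq$, an element of $\SU(L_\kq)$ which maps $y$ to $y'$, is trivial on $A^\perp$, and is congruent to $1$ modulo $m$.

If $\kq\nmid N$, a unit multiple $e$ of $f$ has norm one. We compose the reflection exchanging $y$ and $e$ with the reflection exchanging $e$ and $y'$.

If $\kq\mid N$, put $w=(y+y')/2$, which is congruent to $y$ modulo $N/2$. The maps
$$
x\mapsto x-2h(x,y)y,\qquad x\mapsto x-2\frac{h(x,w)}{h(y,w)}\,w
$$
are isometries of $L_\kq$. They are congruent modulo $N$, and they send $y$ to $-y$ and to $-y'$ respectively. The first followed by the second sends $y$ to $y'$ and is congruent to $1$ modulo $N$. Let $\delta$ be its determinant. We correct it by the isometry which multiplies $f$ by $\delta^{-1}$ and fixes $f^\perp$. This isometry is congruent to $1$ modulo $m$, since $m\,h(f)$ divides $N$.

By Witt's theorem some $g\in\SU(A\otimes E)$ maps $y$ to $y'$. The stabilizer of $y$ is the special unitary group of a Lorentzian space of dimension three, so it has strong approximation. We can therefore modify $g$ so that it lies in $\Gamma_A$.
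\end{proof}

\begin{proposition}\label{prop_transitive}
There are constants $Y$ and $n_1$ such that, for $n>n_1$, all marked unit vectors of $L$ lie in one orbit of $\Gamma^Y$.
\end{proposition}

\begin{proof}
Put $N_1=(T_0^2)!$ and $L'=\{x\in L:h(x,e_0)\in NN_1\cO\}$. The index of $L'$ in $L$ is bounded. Let $r=\lceil c'\log n\rceil$, where $c'$ is a large constant. We show by descending induction on $j\le r$ that:
\begin{quote}
if $f_1,\dots,f_j\in L'$ are pairwise orthogonal positive vectors with $d(f_i)\le T_0$, then the marked unit vectors orthogonal to them lie in one orbit of $\Gamma^Y$.
\end{quote}
The case $j=0$ is the proposition. Let $y,y'$ be two such unit vectors, and let $M\subset L$ be the orthogonal complement of the $f_i$.

Suppose first that $j=r$. We consider sequences from $y$ to $y'$ of marked vectors, each of which is negative or a unit vector, such that consecutive terms span Lorentzian planes $W_i$. By~\eqref{eq_crude} there is such a sequence in $M$ with $\log d(W_i)=O(n^2)$. Here and below we use boxes with $b=2$ to make consecutive terms independent.

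Suppose that such a sequence $(x_i)$ is orthogonal to $f_1,\dots,f_s$. For each negative $x_i$, Lemma~\ref{lem_local} gives a marked unit vector $y_i\in\cO x_i\oplus\cO f_s$. The local solutions are multiples of $x_i$ at the primes dividing $N$, and multiples of $f_s$ at the others. For the other terms put $y_i=x_i$. Apply Lemma~\ref{lem_chain} to $y_{i-1},y_i$ in $S_i=W_i\oplus\cO f_s$, taking all $z_j$ congruent to $y_i$ modulo $NS_i$. We get a new sequence of the same kind, orthogonal to $f_1,\dots,f_{s-1}$, whose planes satisfy
$$
d(W)\ll N^8\bigl(T_0\max_id(W_i)\bigr)^{2/3}.
$$
After $r-2$ steps, all $d(W_i)$ are less than a constant $Y_0$. Construct the $y_i$ once more, using $f_2$. Lemma~\ref{lem_move}, applied to $W_i\oplus\cO f_2$ and $f_1$, shows that $y_{i-1}$ and $y_i$ lie in one orbit of $\Gamma^Y$, where $Y=Y_0T_0^2$.

Suppose now that $j<r$. For $n$ large, Theorem~\ref{th_main1} applies to $M\cap L'$. So there is a path $v_0,\dots,v_l$ in $\cG(M\cap L',T_0)$ whose ends are unit vectors orthogonal to $y$ and to $y'$ respectively. It is enough to find, for each $a$, a marked unit vector orthogonal to the definite lattice $Q$ spanned by $f_1,\dots,f_j,v_a,v_{a+1}$. The statement for $j+1$, with $f_{j+1}=v_0,\dots,v_l$ in turn, will then link $y$ to $y'$.

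The lattice $Q$ is an orthogonal sum of integral lattices with $d\le T_0^2$, so $N_1Q^*\subset Q$. Since $Q\subset L'$, the linear form $h(\cdot,e_0)/N$ is integral on the saturation of $Q$ in $L$. As $L$ is unimodular, it is given there by a vector $w\in L$. Then $e_0-Nw$ is marked and orthogonal to $Q$. Suitable multiples of it are local solutions at the primes dividing $N$. Local solutions at the other primes exist because $Q^\perp\cap L$ has large residual rank. Lemma~\ref{lem_local} gives the required vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main2} and Corollary~\ref{cor_main3}]
The orbit of $e_0$ under $\Gamma_n(m)$ need not consist of marked vectors, because $N$ is larger than $m$. So we first enlarge $\Gamma^Y$. Let $\Gamma'$ be the subgroup generated by the $\Gamma_A$, for the primitive Lorentzian $A$ of rank at most six with $d(A)\le Y$. Assume that $n>n_1\ge 6$.

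We claim that $\Gamma'$ and $\Gamma_n(m)$ have the same image modulo $N$. Let $A$ run over the sublattices spanned by the negative basis vector and five other basis vectors. By strong approximation, $\Gamma_A$ is dense in the product over $\kq\mid N$ of the groups $K_{A,\kq}$, where $K_{A,\kq}$ is the subgroup of level $m$ in $\SU(A_\kq)$. So it suffices to show, for each $\kq$, that the $K_{A,\kq}$ topologically generate the subgroup $K_\kq$ of level $m$ in $\SU(L_\kq)$. Filter $K_\kq$ by the congruence subgroups modulo the positive powers of $\kq$, or of $\varpi$ if $\kq=\kp$. Each graded piece is an additive group of traceless hermitian or skew-hermitian matrices over the residue ring. Since the form is diagonal, such a matrix is a sum of matrices of the same kind supported on two coordinates, and these lift to the $K_{A,\kq}$. If $\kq\nmid m$ there remains the finite quotient, which is a group $\SL_{n+1}$, $\SU_{n+1}$ or $\mathrm{SO}_{n+1}$. It is generated by the subgroups supported on five coordinates. Indeed, by Witt's theorem these subgroups bring any vector of unit norm to a vector supported on four coordinates, one coordinate at a time, because a nondegenerate space of dimension four contains primitive vectors of every norm. They then bring it to a basis vector of that norm, and we conclude by induction on the rank. This proves the claim.

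Let $\gamma\in\Gamma_n(m)$. By the claim we can multiply $\gamma$ by an element of $\Gamma'$ so that $\gamma e_0$ is marked. By Proposition~\ref{prop_transitive}, a further multiplication gives $\gamma e_0=e_0$, that is, $\gamma\in\Gamma_{n-1}(m)$. By induction on $n$, the group $\Gamma_n(m)$ is generated by $\Gamma_{n_1}(m)$ and by the $\Gamma_A$ with $\rk A\le6$ and $d(A)\le Y$.

These lattices $A$ fall into finitely many isometry classes. Each $\Gamma_A$ lies between $\SU(A)$ and its principal congruence subgroup of level $m\,d(A)$. So, together with the $X_n(m)$ for $n\le n_1$, only finitely many compact manifolds $X_A$ occur, up to isometry, as $n$ varies. This proves Theorem~\ref{th_main2}.

Choose a finite generating set for the fundamental group of each of these manifolds. An element of $\Gamma_A$ has the same translation length on $\IB(A)$ as on $\IB^n$, and Corollary~\ref{cor_main3} follows.
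\end{proof}

\end{document}
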